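\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Stab}{S^2\times S^2}
\newcommand{\Tw}{\C P^2\#\overline{\C P^2}}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{question}{Question}\renewcommand{\thequestion}{\Alph{question}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}

\title{No stabilizing manifold works for all exotic disks in the 4-ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

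\begin{abstract}
For every closed simply connected 4-manifold $B$, spin or not, we construct two slice disks in $D^4$ that are topologically isotopic rel.\ boundary and are not smoothly isotopic rel.\ boundary in $D^4\#B$. One pair works simultaneously for all $B$ with $\min(b^+,b^-)$ below a prescribed bound. Analogous results hold for corks and for 2-spheres in 4-manifolds with boundary. In particular, no fixed number of stabilizations with $\Tw$ is enough for any of these objects. The proof uses instantons of small energy to show that a large surgery on a system of disks remembers $SU(2)$ representations of the disk exterior, although the surgered manifold is contractible.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two smooth surfaces in a 4-manifold $X$ form an \emph{exotic pair} if they are topologically, but not smoothly, isotopic rel.\ boundary. There are two classical ways of removing the difference. An \emph{internal stabilization} adds a tube to the surface \cite{BS}; here it always means the connected sum with an unknotted torus. An \emph{external stabilization} replaces $X$ by $X\#B$, where the \emph{stabilizing manifold} $B$ is closed, oriented and simply connected. We use a relative version of the terminology of Malech \cite{Mal}.

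\begin{definition}
Two surfaces in $X$ with the same boundary are \emph{$B$-stably equivalent} if some diffeomorphism of $X\#B$ that fixes the boundary pointwise takes one to the other. They are \emph{$B$-stably isotopic} if it can be chosen smoothly isotopic to the identity rel.\ boundary. We set
\[\beta(B):=\min\{b^+(B),b^-(B)\}.\]
\end{definition}

In a simply connected $X$, every exotic pair is $n(\Stab)$-stably isotopic for some $n$ \cite{Gal,GOP}. Very often one of the two sphere bundles $\Stab$ and $\Tw$ is already enough. This holds for connected surfaces with simply connected complements \cite{AKMRS}, and Malech \cite{Mal} proves it for rim surgery, its variants, and several other constructions.

The examples that resist one $\Stab$ in \cite{LM,Kang,HKM} are detected using a spin structure. Those arguments do not apply after a sum with $\Tw$, and one such sum does make the examples of \cite{Kang,HKM} standard \cite{HKM,AKMRS}. The obstructions of \cite{ADMT,DMT} allow $B$ to be non-spin, but need it to be definite. This leaves room for a single stabilizing manifold, such as $\Tw$, that works for every exotic pair. We show that there is none, even for disks in $D^4$.

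\subsection{Main results}

\begin{mainthm}\label{A}
For every $n\ge1$ there are a knot $K\subseteq S^3$ and smooth disks $\Delta_1,\Delta_2\subseteq D^4$ bounded by $K$ with the following properties.
\begin{itemize}
\item Both complements have fundamental group $\Z$, and the disks are topologically isotopic rel.\ boundary.
\item If $g\geq 0$ and $\beta(B)+g\le n$, then the surfaces obtained from $\Delta_1,\Delta_2$ by $g$ internal stabilizations are not $B$-stably equivalent.
\end{itemize}
\end{mainthm}

For instance, $B$ can be $n(\Stab)$, or $n\C P^2\#l\,\overline{\C P^2}$ with $l$ arbitrary, with either orientation. We deduce Theorem \ref{A} from a statement about 4-manifolds.

\begin{mainthm}\label{B}
For every $n\ge1$ there are compact contractible 4-manifolds $W_1,W_2$, homeomorphic rel.\ boundary, such that $W_1\#B$ and $W_2\#B'$ are not diffeomorphic rel.\ boundary for any stabilizing manifolds $B,B'$ with $\beta(B)\le n$. Moreover, there is a cork $W$ whose boundary involution extends to no diffeomorphism of $W\#B$ with $\beta(B)\le n$.
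\end{mainthm}

The same phenomenon occurs for closed surfaces.

\begin{mainthm}\label{C}
For every $n\ge1$ there is a knot trace containing two topologically isotopic smooth 2-spheres that are not $B$-stably isotopic for any $B$ with $\beta(B)\le n$.
\end{mainthm}

Table \ref{tab} compares these statements with the closest earlier results.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|}\hline
Exotic objects & Remain exotic after & Reference\\\hline
Disconnected surfaces in punctured $K3$ & one $\Stab$ & \cite{LM}\\
Contractible manifolds & one $\Stab$ & \cite{Kang}\\
2-spheres, $\partial X\ne\emptyset$ & one $\Stab$, or one tube & \cite{HKM}\\
Corks & $l\,\C P^2$, or $l\,\overline{\C P^2}$ & \cite{ADMT}\\
Disks in $D^4$ & any $B$ with $\beta(B)=0$ & \cite{DMT}\\
Disks in $D^4$ & $n$ tubes & \cite{Guth}\\\hline
Disks in $D^4$; corks; 2-spheres, $\partial X\neq\emptyset$ & any $B$ with $\beta(B)\le n$ & Theorems \ref{A}--\ref{C}\\\hline
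\end{tabular}
\caption{\label{tab}Exotic objects that survive stabilization.}
\end{table}

In Section \ref{sec:ex} we construct two contractible manifolds, and in Section \ref{sec:gauge} we distinguish them after stabilization. Section \ref{sec:app} contains the proofs of the three theorems.

Several ideas are borrowed. The role of the class $w_3$ in mod 2 instanton theory on connected sums and indefinite manifolds goes back to Donaldson \cite{Don86} and Fintushel--Stern \cite{FS92}; see also Fr\o yshov \cite{Fro} and Daemi--Miller Eismeier \cite{DME}. Compactness from small energy is used as in \cite{FS85}, and our equation involves a variant of holonomy perturbations \cite{Don87}. On the topological side we use Akbulut's exchange of dots and zeros \cite{Akb}, surgery on slice disks \cite{Gor,HKM}, Whitehead doubles of disks \cite{GHKP}, and branched covers of doubles \cite{HK,DMT}. The new ingredients are the family of representations in Lemma \ref{lem:rep} and the metric-independent estimate in Proposition \ref{prop:apriori}.

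\subsection{The role of the boundary and open questions}

All our ambient manifolds have boundary, and the proof needs it: we glue on a fixed cap and use its geometry to isolate a compact set of instantons. We do not settle the closed case, which is highlighted in \cite{Mal}.

\begin{question}
Is every exotic pair of surfaces in a closed simply connected 4-manifold $(\Stab)$-stably isotopic?
\end{question}

The disks of Theorem \ref{A} are built from Whitehead doubles with many clasps.

\begin{question}
Can one use ordinary Whitehead doubles instead?
\end{question}

\subsection{Notation and conventions}

Manifolds are smooth and oriented, and $-X$ is $X$ with the opposite orientation. We regard $G=SU(2)$ as the unit quaternions and $\g$ as the imaginary quaternions. The group $SO(3)=G/\pm1$ acts on both by conjugation, and $\exp$ embeds the open ball of radius $\pi$ in $\g$. For $\g$-valued 2-forms on a closed 4-manifold we write
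\[Q(\omega,\omega')=\int\langle\omega\wedge\omega'\rangle,\qquad Q(\omega)=Q(\omega,\omega)=\|\omega^+\|^2-\|\omega^-\|^2,\]
where $\|\cdot\|$ is the $L^2$ norm. The pairing $Q$ does not depend on the metric, and $Q(F_A)=0$ for every connection on the trivial $G$-bundle.

\section{Large surgeries on systems of disks}\label{sec:ex}

\subsection{The main idea}

Take two systems of disks in $D^4$ with the same boundary, and attach $(-N)$-framed 2-handles to the meridians of their exteriors. This kills both fundamental groups and gives homeomorphic contractible manifolds. However, a flat connection on an exterior extends over the new handles with energy $O(1/N)$. We will count these extensions as solutions of a perturbed instanton equation, and the count will be a smooth invariant.

A sum with $B$ multiplies the count by $w_3^{b^+(B)}$. So we need a family of representations on which $w_3^n\neq0$, and which extends over only one of the two exteriors.

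\subsection{A family of representations}

Fix $n\geq 1$ and set $k=3n+3$, $m=k^2$. The indices $i,j$ run from $1$ to $k$, and $\alpha=(i,j)$ runs over the $m$ pairs. Constants called $C$, and those implicit in $O(\cdot)$, depend only on $n$. For a positive integer $M$, let
\begin{equation}\label{eq:group}
\Gamma=\langle x_j,\ s_{ij}\mid r_1,\dots,r_k\rangle,\qquad r_i=x_i^{-1}\Big(\prod_{j=1}^k[x_j,s_{ij}]\Big)^M .
\end{equation}
Let $\Lambda\subseteq\g^k$ be the Stiefel manifold of $3\times k$ matrices $v=(v_1,\dots,v_k)$ with orthonormal rows. Its columns span $\g$ and satisfy $|v_j|\le1$. The group $SO(3)$ acts freely on $\Lambda$. Put $\bar\Lambda=\Lambda/SO(3)$, and let $w_3$ be the top Stiefel--Whitney class of $\Lambda\times_{SO(3)}\g$. Since $\Lambda$ is $(k-4)$-connected, $H^*(BSO(3);\Z/2)=\Z/2[w_2,w_3]$ injects into $H^*(\bar\Lambda;\Z/2)$ in degrees at most $k-3=3n$. Hence
\begin{equation}\label{eq:w3}
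w_3^{\,b}\ne0\quad\text{for }0\le b\le n.
\end{equation}

\begin{lem}\label{lem:rep}
For all large $M$ there is an $SO(3)$-equivariant embedding
\[\Lambda\times\{y\in\g^k:|y|<1\}\longrightarrow G^{k+m}\]
whose coordinates $(x_j,s_\alpha)$ satisfy
\[x_j=\exp v_j,\qquad |s_\alpha-1|\le C/M,\qquad r_i(x,s)=\exp(-v_i)\exp(v_i+y_i).\]
\end{lem}

\begin{proof}
Set $x_j=\exp v_j$. The derivative at $(1,\dots,1)$ of $(s_1,\dots,s_k)\mapsto\prod_j[x_j,s_j]$ is
\[L_v(\zeta_1,\dots,\zeta_k)=\sum_j(\operatorname{Ad}x_j-1)\zeta_j .\]
When $v_j\ne0$, the image of $\operatorname{Ad}x_j-1$ is $v_j^\perp$. The $v_j$ span $\g$, so $L_v$ is onto. It has the equivariant right inverse $L_v^*(L_vL_v^*)^{-1}$.

Apply the inverse function theorem along the image of this right inverse. As $\Lambda$ is compact, we obtain $\epsilon>0$ and smooth equivariant maps $s_j(v,\zeta)\in G$, defined for $|\zeta|\le\epsilon$, with
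\[s_j(v,0)=1,\qquad\prod_j[x_j,s_j(v,\zeta)]=\exp\zeta .\]
For $M>2/\epsilon$ put $s_{ij}=s_j(v,(v_i+y_i)/M)$. The three displayed properties follow. The map is an embedding because $x$ and $r(x,s)$ smoothly recover $v$ and $y$.
\end{proof}

We denote the image by $\Ss$. The representations of $\Gamma$ in $\Ss$ are exactly the points of $\Lambda=\{y=0\}$. At such a point, the kernel of $dr$ on $T\Ss$ is $T\Lambda$.

\subsection{The contractible manifolds}

\begin{constr}[Two systems of disks]\label{con:disks}
Start with the split union of an $m$-component unlink $T=\bigcup T_\alpha$ and $k$ Hopf links $L_i\cup L_i'$. Write $L=\bigcup L_i$ and $L'=\bigcup L_i'$. The group of $T\cup L$ is free on meridians $s_\alpha$ and $x_j$, and we orient $L'_i$ to represent $x_i^{-1}$.

For each commutator $[x_j,s_{ij}]$ occurring in $r_i$, join small meridians of $L_j$ and $T_{ij}$ to $L'_i$ by arcs. Thicken them to a once-punctured torus, untwisted along both meridians, whose boundary represents this commutator. Choose all these tori disjoint, and band their boundaries into $L_i'$ in order. The new $L_i'$ represents $r_i$.

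The link $T\cup L$ is still an unlink. If we delete either $T$ or $L$, each punctured torus compresses to a disk along a small meridian disk, and this undoes the band sums. So $T\cup L'$ is an unlink, and $L\cup L'$ is still a split union of Hopf links. Define
\begin{itemize}
\item $E_1$ by placing dots on $T\cup L$ and $0$-framed 2-handles on $L'$;
\item $E_2$ by placing dots on $T\cup L'$ and $0$-framed 2-handles on $L$.
\end{itemize}
They have the same boundary $\partial E$. Erasing $T$ from either diagram leaves $D^4$. Thus $E_1,E_2$ are the exteriors of two systems $D_1,D_2\subseteq D^4$ of $m$ disjoint disks with a common boundary link.
\end{constr}

Let $\mu_\alpha\subseteq\partial E$ be the meridian of $T_\alpha$. We will use three facts:
\begin{equation}\label{eq:facts}
\pi_1(E_1)=\Gamma;\qquad x_j=1\text{ in }\pi_1(E_2);\qquad\text{the $\mu_\alpha$ normally generate both groups.}
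\end{equation}

\begin{constr}[Large surgery]
For $\nu=1,2$ and $N>0$, let $C_\nu$ be $E_\nu$ with a $(-N)$-framed 2-handle attached along each $\mu_\alpha$. It is a simply connected 2-handlebody of Euler characteristic one, hence contractible. The identification $\partial C_1=\partial C_2$ extends to a homeomorphism \cite{Fre}.
\end{constr}

\begin{thm}\label{thm:key}
Let $M$ be large, and let $N$ be large depending on $M$. If $B,B'$ are stabilizing manifolds and $b^+(B)\le n$, then $C_1\#B$ and $C_2\#B'$ are not diffeomorphic rel.\ boundary.
\end{thm}

\section{Instantons of small energy}\label{sec:gauge}

This section proves Theorem \ref{thm:key}. Set $U=-C_1$ and $X_\nu=C_\nu\cup U$, a homotopy 4-sphere. We define an invariant of $X_\nu\#B$ under diffeomorphisms that are the identity on $U$, and then compute it.

\subsection{The setting}

\subsubsection{Two standard tools}
Connections are of class $L^6_1$, hence continuous, and gauge transformations are of class $L^6_2$. The first tool is Uhlenbeck's gauge fixing, combined with the elliptic estimate for $d^*+d^+$ \cite{Uhl}, \cite[\S2.3]{DK}.

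\smallskip\noindent\textbf{(U)} On a Riemannian 4-ball, a connection with $\|F\|$ and $\|F^+\|_{L^\infty}$ small is gauge equivalent, on a smaller ball, to $d+a$ with $\|a\|_{L^6_1}\le \mathrm{const}\cdot(\|F\|+\|F^+\|_{L^\infty})$. On sufficiently small geodesic balls of any metric, the threshold for $\|F\|$ is universal.

\smallskip
The second is the localized Euler class, which comes from the Sard--Smale theorem.

\smallskip\noindent\textbf{(E)} Let a smooth Fredholm section of index $d$ over a Banach manifold have compact zero set. A generic small perturbation defines a class in $H_d(\,\cdot\,;\Z/2)$, invariant under homotopies with compact total zero set. If the zero set is a closed manifold whose tangent spaces are the kernels of the linearization, then the class is Poincar\'e dual, in that manifold, to the mod 2 Euler class of the cokernel bundle.

\subsubsection{Long handles}
Let $Z_\nu=E_\nu\cup(-E_1)$. Each $\mu_\alpha$ has a neighborhood $S^1\times D^3$ in $Z_\nu$ that meets $\partial E$ in $S^1\times(\text{equatorial disk})$, with the $0$-framing. Use coordinates $(\theta,z)$ on $S^1\times S^2$, where $S^2=\C\cup\infty$ and the hemisphere $|z|\le1$ lies in $-E_1$.

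\begin{constr}\label{con:neck}
Replace this neighborhood by a chain $\Omega_\alpha$ consisting of \emph{blocks}
\[\Omega_\alpha^l=S^1\times[l-1,l]\times S^2\quad(0\le l\le N),\]
with coordinates $(\theta,u,z)$, and a cap $\Omega_\alpha^{N+1}=D^2\times S^2$. Glue block $0$ to the rest of $Z_\nu$ and to block $1$ by the identity. For $1\le l\le N$, glue block $l$ to the next piece by $(\theta,z)\mapsto(\theta,e^{-\mathrm i\theta}z)$. Then $\Omega_\alpha$ is an $S^2$-bundle over a disk.

Fix a cutoff function $\chi$ rising from $0$ to $1$ across a block. For $c=(c_1,c_2)$ with $|c_1|,|c_2|<1/4$, extend the indices by $c_{l+2}=c_l$. Let $\Phi_c$ be the disk given by
\[z=(1-\chi)c_l+\chi e^{\mathrm i\theta}c_{l+1}\ \text{ in block }l\quad(1\le l\le N),\qquad z=c_{N+1}\ \text{ in the cap}.\]
Orient it by $(u,\theta)$. A winding number count shows that two generic such disks have intersection number $\pm1$ in each of these $N$ blocks, always with the same sign. Replacing the initial coordinate $z$ by $\bar z$ if necessary, we make the sign positive.
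\end{constr}

With this choice the hemispheres $|z|\le1$ form an $(+N)$-framed handle on $-E_1$, and the other hemispheres form a $(-N)$-framed handle on $E_\nu$. So the resulting manifold is $X_\nu$. We let $X=X_\nu\#B$, taking the sum in $E_\nu$, away from the chains.

Give the chains a \emph{standard metric}: choose once and for all a metric on the infinite twisted chain that is invariant under shifting the blocks, and fixed extensions to block $0$ and to the cap. Extend it over the rest of $U$ independently of $N$. A metric on $X$ is \emph{admissible} if it agrees with this one on $U$.

Choose a base point $p$ in the interior of $-E_1$, outside the chains, and based loops in $U$ representing the generators \eqref{eq:group}. The loop $s_\alpha$ follows a path $\lambda_\alpha$ to the point $\theta=u=z=0$ of $\Omega_\alpha$, goes around the circle $u=z=0$, and returns along $\lambda_\alpha$. We arrange that each loop has an arc that it traverses once and that the other loops miss. Then the holonomy map $\Hol$, from connections modulo gauge transformations trivial at $p$ to $G^{k+m}$, is an $SO(3)$-equivariant submersion.

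\subsection{The perturbed equation}

A \emph{sweep-out} is a family of loops $\Phi(a,\varphi)$, with $a\in[0,1]$ and $\varphi\in[0,2\pi]$, that ends at a constant loop, together with a path from $p$ to $\Phi(0,0)$. For a connection $A$, let $\Pi(a,\varphi)$ be parallel transport along this path, then along $\Phi(\cdot,0)$, and then along $\Phi(a,\cdot)$. Set $h(a)=\Pi(a,0)^{-1}\Pi(a,2\pi)$. For $\xi\in\g$ and a $\g$-valued 2-form $\omega$, define
\[\ell_{\Phi,\xi}(\omega)=\int_0^1\!\!\int_0^{2\pi}\big\langle\xi,\ \im\big(h(a)\,\Pi^{-1}\omega(\partial_a\Phi,\partial_\varphi\Phi)\,\Pi\big)\big\rangle\,d\varphi\,da .\]
The usual formula for the variation of holonomy is
\begin{equation}\label{eq:var}
h'=-h\int_0^{2\pi}\Pi^{-1}F_A(\partial_a\Phi,\partial_\varphi\Phi)\,\Pi\,d\varphi .
\end{equation}
Since $h(1)=1$, it gives the exact identity
\begin{equation}\label{eq:stokes}
\ell_{\Phi,\xi}(F_A)=\langle\xi,\im h(0)\rangle .
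\end{equation}

\begin{constr}[Two perturbations]\label{con:pert}
Let $\xi=(\xi_\alpha)\in\g^m$. We use two families of sweep-outs in $\Omega_\alpha$.
\begin{enumerate}
\item The disks $\Phi_c$, averaged with a fixed smooth probability measure in $c$. They are swept out by the circles $u=\mathrm{const}$ and then by concentric circles in the cap, all based at $\theta=0$. The initial path is $\lambda_\alpha$ followed by the segment from $z=0$ to $z=c_1$.
\item The fibers $S^2$ over $(u,\theta)\in[0,N]\times[0,2\pi)$, with measure $du\,d\theta/2\pi$, oriented to meet the disks positively. They are swept out by latitudes, starting from $z=0$. The initial path is $\lambda_\alpha$ followed, inside $z=0$, by the ray $\theta=0$ and then by an arc with $u$ constant.
\end{enumerate}
Define $P=P(A,\xi)$ by requiring that $Q(P,\omega)$ be the integral of $\ell_{\Phi,\xi_\alpha}(\omega)$ over the first family, summed over $\alpha$. Define $P'$ in the same way from the second family, and put $P_t=(1-t)P+tP'$.
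\end{constr}

Both families cover the chains with uniformly bounded density; for the disks this holds because $\max(\chi,1-\chi)\ge1/2$. Thus $P$ and $P'$ are bounded measurable forms. In the standard metric,
\begin{equation}\label{eq:size}
|P_t|\le C|\xi|,\qquad\|P_t\|\le C\sqrt N|\xi| .
\end{equation}
They are gauge equivariant and depend smoothly on $A$ in the $C^0$ norm. The averaged form of \eqref{eq:stokes} extends from smooth connections to $L^6_1$ connections by continuity. Note that $P$ is supported in $U$ and depends only on $A|_U$ and $\xi$.

Let $\tau_\alpha$ and $\sigma_\alpha$ be the real 2-forms dual to integration over the two families. Explicitly, $\sigma_\alpha=du\wedge d\theta/2\pi$ on $0\le u\le N$, and it is zero elsewhere. Products of these forms compute averaged intersection numbers, so
\begin{equation}\label{eq:int}
\int\tau_\alpha\wedge\tau_\alpha=\int\tau_\alpha\wedge\sigma_\alpha=N,\qquad\sigma_\alpha\wedge\sigma_\alpha=0 .
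\end{equation}

Let $\mathcal C(X)$ be the space of pairs $(A,\xi)$ modulo gauge, where $A$ is a connection on the trivial $G$-bundle with $\Hol(A)\in\Ss$. A gauge transformation acts on $\xi$ through its value at $p$. All these connections are irreducible, so $\mathcal C(X)$ is a Banach manifold. The coordinate $v$ on $\Ss$ gives a map $\mathcal C(X)\to\bar\Lambda$. We study the equation
\begin{equation}\label{eq:main}
\big(F_A-P_t(A,\xi)\big)^+=0
\end{equation}
in $L^6$. The derivative of $P_t$ is compact, because $L^6_1\to C^0$ is compact. Hence \eqref{eq:main} is a Fredholm section. Since $\Ss$ has codimension $3m-\dim\Lambda$, its index is
\begin{equation}\label{eq:index}
-3(1+b^+(B))+3m-(3m-\dim\Lambda)=\dim\bar\Lambda-3b^+(B).
\end{equation}

\subsection{The energy estimate}

Set $e=e(A,\xi):=(\|F_A\|^2+N|\xi|^2)^{1/2}$. We consider two situations:
\begin{enumerate}
\item[(a)] $t=0$, and the metric is admissible;
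\item[(b)] $t\in[0,1]$, and the metric is admissible and standard on the whole of each chain.
\end{enumerate}

\begin{prop}\label{prop:apriori}
Let $\delta>0$ be small, $M$ large depending on $\delta$, and $N$ large depending on both. In either situation, every solution of \eqref{eq:main} with $e\le\delta/\sqrt N$ satisfies
\[e\le\frac{\delta}{2\sqrt N}\qquad\text{and}\qquad|y|\le\frac12 .\]
The choices of $\delta,M,N$ do not depend on $B$ or on the metric outside $U$.
\end{prop}

\begin{proof}
In situation (a) we only use the statements about $P$, which take place inside $U$.

\emph{Step 1: holonomy along a chain.} For $1\le l\le N+1$, let $f_l$ be $|\xi|$ plus the $L^2$ norm of $F_A$ on $\Omega^l_\alpha$ and its neighbors. By Cauchy--Schwarz,
\[\sum_lf_l\le C\big(\sqrt N\|F_A\|+N|\xi|\big)\le C\delta .\]
We have $|F_A^+|\le C|\xi|$ by \eqref{eq:size}. So (U) shows that a loop with a null-homotopy of bounded Lipschitz constant in $\Omega_\alpha^l$ has holonomy $1+O(f_l)$. In situation (a) we need this only in the region $|z|\le1/2$. The constant is uniform because the blocks are isometric.

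Cutting null-homotopies into blocks, we get $h=1+O(\delta)$ for every sweep-out in Construction \ref{con:pert}. In the same way, each transport $\Pi$ agrees up to $O(\delta)$ with transport along a reference path to the same point. The reference path follows $\lambda_\alpha$, the ray $\theta=z=0$, an arc in $z=0$ with $u$ constant, and a radial arc in the fiber.

Let $\tilde\xi_\alpha$ be the transport of $\xi_\alpha$ along the reference paths, so that $|\tilde\xi_\alpha|=|\xi_\alpha|$. Pointwise on $\Omega_\alpha$,
\[P=\tilde\xi_\alpha\tau_\alpha+O(\delta|\xi|),\qquad P'=\tilde\xi_\alpha\sigma_\alpha+O(\delta|\xi|).\]
The chains are disjoint and have volume $O(N)$. Hence \eqref{eq:int} gives
\begin{equation}\label{eq:QP}
Q(P,P_t)=N|\xi|^2+O(\delta e^2),\qquad Q(P_t)=(1-t^2)N|\xi|^2+O(\delta e^2).
\end{equation}

\emph{Step 2: pairing with the curvature.} Put $w=1/M+1/\sqrt N$. For a disk $\Phi_c$, the element $h(0)$ is within $Cf_1$ of the holonomy of $s_\alpha$. So $|h(0)-1|\le Cw$ by Lemma \ref{lem:rep}. For a sphere, $h(0)=1$. By \eqref{eq:stokes},
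\begin{equation}\label{eq:QF}
|Q(P,F_A)|\le Cw|\xi|,\qquad Q(P',F_A)=0 .
\end{equation}

\emph{Step 3: Chern--Weil.} The form $R=F_A-P_t$ is anti-self-dual, and $Q(F_A)=0$. Using \eqref{eq:QP} and \eqref{eq:QF},
\[\|R\|^2=-Q(R)=2Q(P_t,F_A)-Q(P_t)\le C\big(w|\xi|+\delta e^2\big).\]
Next, $Q(P,P_t)=Q(P,F_A)-Q(P,R)$ gives
\[N|\xi|^2\le C\big(w|\xi|+\sqrt N|\xi|\,\|R\|+\delta e^2\big),\]
and therefore $N|\xi|^2\le C(w|\xi|+\|R\|^2+\delta e^2)$. By \eqref{eq:size} we have $e^2\le C(\|R\|^2+N|\xi|^2)$. Combining these inequalities,
\[e^2\le C\,\frac{w\,e}{\sqrt N}+C\delta e^2 .\]
For small $\delta$ this yields $e\le Cw/\sqrt N$. The right side is at most $\delta/(2\sqrt N)$ once $M$ and $N$ are large.

\emph{Step 4: the relators.} Each $r_i$ has a null-homotopy in a compact part of the interior of $U$ whose geometry depends on $M$ but not on $N$. There $\|F_A\|$ and $\|F_A^+\|_{L^\infty}$ tend to zero as $N\to\infty$. By (U), $r_i(\Hol A)\to1$ uniformly over all the solutions in question. Lemma \ref{lem:rep} then gives $|y|\le1/2$ for large $N$.
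\end{proof}

Fix such $\delta,M,N$, with $\delta$ below $1$ and below the universal threshold in (U). Call a solution \emph{small} if $e<\delta/\sqrt N$.

\begin{lem}\label{lem:compact}
The space of small solutions is compact. This remains true over a path of metrics in situation (a), and over $t\in[0,1]$ in situation (b).
\end{lem}

\begin{proof}
Along a sequence of small solutions, $F^+$ is bounded in $L^\infty$ and $\|F\|$ is below the universal threshold. By (U) and patching of gauges, the connections are bounded in $L^6_1$ modulo gauge, after passing to a subsequence. A further subsequence converges in $C^0$, with $\xi$ and the parameter converging too. Then $P_t$ converges in $L^\infty$, and the equation in Coulomb gauge improves the convergence to $L^6_1$. By Proposition \ref{prop:apriori}, the limit has holonomy in $\Ss$ and is small.
\end{proof}

\begin{definition}
Apply (E) to \eqref{eq:main} with $t=0$ on the open set $\{e<\delta/\sqrt N\}\subseteq\mathcal C(X)$. We denote by $I(X)\in H_*(\bar\Lambda;\Z/2)$ the image of the resulting class.
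\end{definition}

By Lemma \ref{lem:compact}, $I(X)$ does not depend on the admissible metric. All other data in its definition lie in $U$. So \emph{$I$ is preserved by diffeomorphisms that are the identity on $U$.} The same lemma allows us to compute it in situation (b) with $t=1$.

\subsection{Computing the invariant}

\begin{prop}\label{prop:compute}
For every stabilizing manifold $B$,
\[I(X_1\#B)=w_3^{\,b^+(B)}\cap[\bar\Lambda],\qquad I(X_2\#B)=0 .\]
\end{prop}

\begin{proof}
Take $t=1$ and write $R=F_A-P'$. On $\Omega_\alpha$ we have $P'=\eta\,\sigma_\alpha$ for some bounded section $\eta$, because the functional defining $P'$ only sees restrictions to fibers. Thus $Q(P')=0$. Also $Q(P',F_A)=0$ by \eqref{eq:stokes}. Hence
\begin{equation}\label{eq:null}
Q(R)=0\quad\text{for every pair }(A,\xi),
\end{equation}
and the equation $R^+=0$ is equivalent to $F_A=P'$.

\emph{The solutions.} A solution is flat outside the regions $0\le u\le N$. On $\Omega_\alpha$ its curvature vanishes whenever one argument is tangent to a fiber. The fibers are simply connected, so $A$ is pulled back from the base disk. It follows that $h\equiv1$ on each fiber and that $\eta=\tilde\xi_\alpha$.

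Cut the annulus $0\le u\le N$ along $\theta=0$, and trivialize the bundle by transport along the reference paths. In this gauge the curvature is $\xi_\alpha\,du\wedge d\theta/2\pi$, so the connection form is $-\xi_\alpha\theta\,du/2\pi$. By \eqref{eq:var}, the circle at height $u$ has holonomy $\exp((N-u)\xi_\alpha)$. Thus $\xi_\alpha$ determines $A|_{\Omega_\alpha}$ up to gauge, and
\begin{equation}\label{eq:exp}
\Hol_{s_\alpha}(A)=\exp(N\xi_\alpha).
\end{equation}
For a small solution $N|\xi_\alpha|<\delta$, so \eqref{eq:exp} determines $\xi_\alpha$.

Conversely, take a flat connection on the complement of the chains with holonomy in $\Ss$. It extends over the chains by these abelian models. The extension has $Q(F_A)=0$, so its bundle is trivial. It solves the equation and has $e\le C/(M\sqrt N)$, so it is small. The complement of the chains has fundamental group $\pi_1(Z_\nu)$. Small solutions therefore correspond exactly to the conjugacy classes of representations of $\pi_1(Z_\nu)$ whose values on $(x_j,s_\alpha)$ lie in $\Ss$.

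For $\nu=2$ there are none: all $x_j$ are trivial by \eqref{eq:facts}, while $v\neq0$ on $\Ss$. For $\nu=1$, the manifold $Z_1$ is the double of the 2-handlebody $E_1$, so $\pi_1(Z_1)=\Gamma$. The small solutions then form a smooth copy of $\bar\Lambda$.

\emph{The linearization.} Fix a small solution on $X_1\#B$. Let $\dot R$ be the derivative of $R$ along a tangent vector $(\dot A,\dot\xi)$ to $\mathcal C(X)$. Since $R=0$ at the solution, the second order term of \eqref{eq:null} gives $Q(\dot R)=0$.

Choose a $b^+(B)$-dimensional space $H$ of closed real 2-forms, compactly supported in the punctured $B$, on which the intersection form is positive definite. The connection is trivial there. Transport along a fixed path from $p$ identifies $H\otimes\g$ with a space of $d_A$-closed forms.

Suppose that $\dot R^+=\omega^+$ with $\omega\in H\otimes\g$. On the support of $\omega$ we have $\dot R=d_A\dot A$, so $Q(\dot R,\omega)=0$. Since $\dot R-\omega$ is anti-self-dual,
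\[-\|\dot R-\omega\|^2=Q(\dot R-\omega)=Q(\omega)\ge0 .\]
Thus $\omega=0$ and $\dot R=0$. In particular, $H\otimes\g$ injects into the cokernel, and every element of the kernel satisfies $\dot R=0$.

For an element of the kernel, $\dot A$ is $d_A$-closed on the flat region. The variation of $\Hol$ is then tangent to $\Ss$ and killed by $dr$, so it is tangent to $\Lambda$. After subtracting a vector tangent to the space of solutions, we may assume that it vanishes. Then $\dot A$ is $d_A$-exact on the complement of the chains.

On $\Omega_\alpha$ we have $d_A\dot A=\dot\eta\,\sigma_\alpha$. Because $H^1(S^2)=0$, an infinitesimal gauge transformation makes $\dot A$ a pullback from the base. We can also make it preserve the trivialization along the reference paths. In this gauge $\dot\eta=\dot\xi_\alpha$, so $\dot A$ is the variation of the abelian model in the direction $\dot\xi_\alpha$. Differentiating \eqref{eq:exp} shows that $\dot\xi_\alpha=0$, so $\dot A$ is exact on $\Omega_\alpha$ too. Normalized along $\lambda_\alpha$, the primitives agree on the connected overlaps. Hence $\dot A$ is an infinitesimal gauge transformation.

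So the kernel is the tangent space of $\bar\Lambda$. By \eqref{eq:index} the cokernel has dimension $3b^+(B)$, and therefore equals $H\otimes\g$. This identification is $SO(3)$-equivariant, so the cokernel bundle is the sum of $b^+(B)$ copies of $\Lambda\times_{SO(3)}\g$. The formula follows from (E).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
A diffeomorphism $C_1\#B\to C_2\#B'$ rel.\ boundary can be made the identity on a collar, and then extends by the identity over $U$. So $I(X_1\#B)=I(X_2\#B')=0$. If $b^+(B)\le n$, this contradicts Proposition \ref{prop:compute}, by \eqref{eq:w3} and Poincar\'e duality on $\bar\Lambda$.
\end{proof}

\section{Applications: corks, disks and 2-spheres}\label{sec:app}

\subsection{Corks}

We use the following operation on a boundary sum $V\natural V'$ of contractible manifolds. Attach a 3-handle along the summing sphere, and then fill the component $\partial V'$ with a contractible manifold. The result is $V\#\Sigma$ for a homotopy 4-sphere $\Sigma$. We call this \emph{capping the second summand}. Diffeomorphisms rel.\ boundary extend over it, provided the same filling is used on both sides.

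\begin{proof}[Proof of Theorem \ref{B}]
Set $W_\nu=C_\nu\natural(-C_\nu)$, and suppose that $W_1\#B\cong W_2\#B'$ rel.\ boundary. Capping the second summand with $C_1$ gives
\[C_1\#\Sigma\#B\cong C_2\#\Sigma'\#B'\quad\text{rel.\ boundary},\]
for homotopy spheres $\Sigma,\Sigma'$. Theorem \ref{thm:key} implies $b^+(B)>n$. Reversing orientations and capping the other summand gives $b^-(B)>n$.

For the cork, let $W=W_1\natural W_2$, with the boundary involution that exchanges the two summands. It extends to a homeomorphism \cite{Fre}. A smooth extension over $W\#B$ would be a diffeomorphism $(W_1\natural W_2)\#B\cong(W_2\natural W_1)\#B$ rel.\ boundary. Capping the second summand and applying the first part gives $\beta(B)>n$.
\end{proof}

\subsection{Doubled disks}

From now on we take $N$ even.

\begin{constr}\label{con:double}
Let $b=D^2\times D^2$ and $V=D^2\times\partial D^2\subseteq\partial b$. In the complementary solid torus, plumb a flat annulus along the core with a small annulus having $q$ full twists. The boundary is the $q$-clasped Whitehead pattern. It is unknotted in $\partial b$ and has linking number zero with the core of $V$. Let $d\subseteq b$ be the trivial disk it bounds.

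The double cover $\tilde b$ branched along $d$ is a 4-ball, and $V$ lifts to two solid tori $V^\pm$. By \cite{AK}, $\partial\tilde b$ is surgery on the Hopf link with framings $(0,2q)$, and $V^\pm$ are neighborhoods of $0$-framed meridians of the first component. A slam dunk and a Rolfsen twist show that $V^+$ is unknotted in $\partial\tilde b=S^3$, with framing $\pm2q$. So gluing $\tilde b$ along $V^+$, in place of $b$ along $V$, attaches a 2-handle with framing $\pm2q$ instead of $0$. We choose $q=\pm N/2$ so that this framing is $-N$.

Identify the tubular neighborhood of each component of $D_\nu$ with a copy $b_\alpha$ of $b$, and replace that component by $d$. Join the resulting $m$ disks by $m-1$ bands, along a tree of arcs in $S^3$ that does not depend on $\nu$. This gives two disks $\Delta^0_1,\Delta_2^0\subseteq D^4$ with the same boundary knot. Let $\widetilde W_\nu$ be the double cover of $D^4$ branched along $\Delta^0_\nu$.
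\end{constr}

\begin{lem}\label{lem:cover}
We have $\pi_1(D^4\setminus\Delta^0_\nu)\cong\Z$. Moreover, one can glue $-E_1$ to $\widetilde W_\nu$ along a part of the boundary disjoint from the branch set so as to obtain $C_\nu\#\Sigma_\nu$, where $\Sigma_\nu$ is a homotopy 4-sphere. The gluing and the identification of the resulting boundary do not depend on $\nu$.
\end{lem}

\begin{proof}
Let $b'$ be the 4-ball formed by the $b_\alpha$ and neighborhoods of the arcs. Then $\Delta_\nu^0$ is a trivial disk in $b'$, and $D^4=E_\nu\cup_{V'}b'$. Here $V'\subseteq\partial E$ is the genus $m$ handlebody formed by neighborhoods of the $\mu_\alpha$ and of the arcs. The map $\pi_1(V')\to\pi_1(b'\setminus\Delta_\nu^0)=\Z$ is trivial. Van Kampen's theorem and \eqref{eq:facts} give the first claim.

It also follows that $\widetilde W_\nu$ consists of the ball $\tilde b'$ and two copies $E^\pm_\nu$ of $E_\nu$, attached along the two lifts $V'^\pm$. Absorbing the neighborhoods of the arcs into $E_\nu^+$, we see that $E^+_\nu\cup\tilde b'$ is $E_\nu$ with the 2-handles $\tilde b_\alpha$ attached. Hence
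\[\widetilde W_\nu=C_\nu\cup_{V'^-}E_\nu^- .\]

Now glue $-E_1$ to $E^-_\nu$ along the closure of $\partial E\setminus V'$. The union of these two pieces is $Z_\nu$ with $V'\times[0,1]$ removed, and $V'\times[0,1]$ is a neighborhood of a wedge of $m$ circles. The manifold we have built is thus obtained from $C_\nu$ by removing a neighborhood of such a wedge from its interior and inserting $Z_\nu\setminus(V'\times[0,1])$.

Since $C_\nu$ is simply connected, an isotopy rel.\ boundary moves this neighborhood into a 4-ball. So our manifold is $C_\nu\#\Sigma_\nu$, where $\Sigma_\nu$ is obtained from $S^4$ by the same operation. The group $\pi_1(\Sigma_\nu)$ is the quotient of $\pi_1(Z_\nu)$ by the $\mu_\alpha$, which is trivial by \eqref{eq:facts}. Finally,
\[\chi(\Sigma_\nu)=(2-2m)+2-2(1-m)=2,\]
so $\Sigma_\nu$ is a homotopy sphere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Carry out all the constructions with $2n$ in place of $n$. Let $\Delta_\nu$ be the boundary sum of $\Delta_\nu^0$ with its mirror image, and let $K=\partial\Delta_\nu$. Both complements have fundamental group $\Z$. By Conway--Powell \cite[Theorem 1.2]{CP}, two locally flat disks in $D^4$ with the same boundary and with group $\Z$ are topologically ambient isotopic rel.\ boundary. This proves the first point.

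After $g$ internal stabilizations and a sum with $B$, the branched double cover is
\[\big(\widetilde W_\nu\natural(-\widetilde W_\nu)\big)\#\widetilde B,\qquad\widetilde B=B\#B\#g(\Stab).\]
A $B$-stable equivalence can be made linear on normal disks. It then lifts to a diffeomorphism of these covers rel.\ boundary. Applying Lemma \ref{lem:cover} to both summands gives
\[W_1\#\Sigma_1\#(-\Sigma_1)\#\widetilde B\ \cong\ W_2\#\Sigma_2\#(-\Sigma_2)\#\widetilde B\quad\text{rel.\ boundary}.\]
Since $\beta(\widetilde B)=2\beta(B)+g\le2n$, this contradicts Theorem \ref{B}.
\end{proof}

\subsection{Closed surfaces}

We pass from disks to spheres by means of the knot trace, as in \cite{HKM}.

\begin{proof}[Proof of Theorem \ref{C}]
Let $K,\Delta_1,\Delta_2$ be as in Theorem \ref{A}. Let $X_K$ be $D^4$ with a $0$-framed 2-handle attached along $K$, and let $S_\nu\subseteq X_K$ be the union of $\Delta_\nu$ and the core of the handle. The topological isotopy of the disks extends by the identity over the handle, so $S_1$ and $S_2$ are topologically isotopic.

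Suppose that they are smoothly isotopic in $X_K\#B$. The ambient isotopy can be taken rel.\ boundary. Surgery on a 2-sphere with trivial normal bundle does not depend on its parametrization or framing. So the two surgered manifolds are diffeomorphic rel.\ boundary.

Surgery on $S_\nu$ turns $X_K$ into the exterior of $\Delta_\nu$, with its boundary identified with $0$-surgery on $K$. Hence the exteriors of $\Delta_1$ and $\Delta_2$ in $D^4\#B$ are diffeomorphic rel.\ boundary. Gluing back the neighborhoods of the disks gives a $B$-stable equivalence between them. By Theorem \ref{A}, $\beta(B)>n$.
\end{proof}

\end{document}
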